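# The Calderón problem for smooth quasilinear media in arbitrary geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$ we prove that boundary measurements determine a smooth quasilinear conductivity law $J(x,u,du)$, up to an explicit gauge, on the potentials and fields that the measurements reach. No analyticity and no geometric hypothesis is needed. We deduce this from a uniqueness theorem for all real scalar second-order elliptic operators, with data on one boundary patch. We also prove that products of solutions are complete in $L^1$ on every smooth manifold. The main tool is an energy estimate for an ultrahyperbolic equation in a negatively curved conformal metric.

## 1. Introduction

Throughout, $n\ge3$. Manifolds are compact and connected, with nonempty smooth boundary. Coefficients are real and smooth unless stated otherwise.

### 1.1 Previous results

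**Quasilinear equations.** Chen and Jin [1] study $\operatorname{div}(a(x,u,du)\gamma(x)du)=0$, where $\gamma$ is known and comes from a simple conformally transversally anisotropic (CTA) metric. They recover the Taylor series of $a$ at zero gradient. The Euclidean case is in [2], and a two-dimensional anisotropic result is in [3]. Shankar [4] recovers some nonanalytic laws that do not depend on $x$. Sun and Uhlmann [5] determine an unknown matrix $\gamma(x,u)$ up to diffeomorphism when $n=2$ or the coefficients are real analytic.

**Linear equations.** OpenAI [6] recently proved that the Dirichlet-to-Neumann map of $\Delta_g$ on one patch determines a smooth metric; see also [7]. A companion manuscript treats connection Laplacians. General drifts and potentials are not covered. They matter here, because the linearization of a quasilinear equation at a nonconstant solution is usually not self-adjoint. A metric and a potential have been recovered together in the analytic case [8].

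**Products of solutions.** Completeness is known in Euclidean domains [9], in special geometries such as those of [10], and for analytic backgrounds by Busch, Liimatainen and Uhlmann [11]. As [11] points out, the uniqueness theorem of [6] is not known to imply it.

### 1.2 New results

A *flux* is a smooth vector density $J(x,s,p)$, defined for $(x,p)\in T^*M$ and $s\in\mathbb R$, such that $J(x,s,0)=0$ and $J_p(x,s,0)$ has positive definite symmetric part. A solution of
$$\operatorname{div}J(x,u,du)=0,\qquad u|_{\partial M}=f,$$
is *elliptic* if $J_p(x,u,du)$ has the same positivity on $M$.

Let $J_1,J_2$ be fluxes. Let $\mathcal U\subset C^\infty(\partial M)$ be an open set containing the constants. Assume that both equations have smooth elliptic solutions $u_j^f$ for $f\in\mathcal U$, which depend continuously on $f$ and are constant when $f$ is constant. Such a set always exists, by the implicit function theorem. The measurements are
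$$N_jf=\nu\cdot J_j(x,u_j^f,du_j^f)|_{\partial M}.$$

For $x\in M^\circ$, call $(f,x)$ *accessible* if a smooth path $f_t$ in $\mathcal U$ joins a constant to $f$ with $u_1^{f_t}(x)$ independent of $t$. Put
$$\mathcal R=\{(x,u_1^f(x),du_1^f(x)):(f,x)\text{ accessible}\}.$$
We show in §7 that $\mathcal R$ is an open neighborhood of $\{p=0\}$ over $M^\circ$. If $\mathcal U=C^\infty(\partial M)$, then $\mathcal R$ is the set of **all** interior 1-jets of the solutions $u_1^f$. In that case $\mathcal R$ is optimal, since changing $J_1$ outside $\overline{\mathcal R}$ does not affect the data.

**Theorem 1.** *Suppose $N_1=N_2$ on $\mathcal U$. Then there are*

- *a smooth family $\Phi_s$, $s\in\mathbb R$, of diffeomorphisms of $M$ fixing $\partial M$ pointwise, and*
- *an antisymmetric tensor density $\omega(x,s)$ with $\partial_i\omega^{ij}=0$ in $M$ and $\omega\nu=0$ on $\partial M$,*

*such that on $\mathcal R$*
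$$J_1(x,s,p)=|\det D|\,D^{-1}J_2(\Phi_s(x),s,D^{-T}p)+\omega(x,s)p,\qquad D=D_x\Phi_s+\partial_s\Phi_s\otimes p. \tag{1.1}$$

Both ambiguities occur. The first term is the change of variables $x\mapsto\Phi_{u(x)}(x)$. The second is a current with zero divergence and zero boundary flux for every $u$. Neither changes the measurements near constants.

**Corollary 2.** *Suppose in addition that $J_j=a_j(x,s,p)\gamma_j(x,s)p$, with $a_j>0$ scalar and $\gamma_j$ symmetric. Then $\omega=0$ and $\Phi_s=\Phi$ is independent of $s$, so $a_1\gamma_1=\Phi^*(a_2\gamma_2)$ on $\mathcal R$. If $\gamma_1=\gamma_2=\gamma(x)$, then $a_1=a_2$ on $\mathcal R$.*

This removes the CTA, simplicity and known-metric hypotheses from [1], and it recovers the law itself rather than its Taylor series. For $a_j=1$ it solves the problem of [5] for smooth coefficients in every dimension $n\ge3$.

Call a scalar second-order operator *admissible* if its principal matrix is positive definite and its Dirichlet problem is uniquely solvable. It need not be self-adjoint. Transposes and kernels refer to a fixed smooth density.

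**Theorem 3.** *Let $L_j$ be admissible on $M_j$, $j=1,2$, where the boundaries share a nonempty open set $\Gamma$. Let $\mathcal N_j$ be the sum of a strictly outward vector field and a function along $\Gamma$. Suppose that the solutions of $L_ju=0$ with boundary value $f$ satisfy $\mathcal N_1u_1^f=\mathcal N_2u_2^f$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma)$.*

*Then there are a diffeomorphism $\Phi:M_1^\circ\cup\Gamma\to M_2^\circ\cup\Gamma$ and positive smooth functions $c,\lambda$, with $\Phi=\mathrm{id}$ and $c=1$ on $\Gamma$, such that for all $v$ and all $f\in C_c^\infty(\Gamma)$*
$$(L_2v)\circ\Phi=\lambda L_1(c^{-1}\,v\circ\Phi),\qquad u_2^f\circ\Phi=c\,u_1^f. \tag{1.2}$$

**Theorem 4.** *Let $L$ be admissible on $M$, and let $\Gamma\subset\partial M$ be nonempty and open. Suppose $V\in L^\infty(M)$ and $\int_MVuv=0$ whenever $Lu=0$, $L^tv=0$ and the boundary values of $u,v$ lie in $C_c^\infty(\Gamma)$. Then $V=0$. Equivalently, these products span a dense subspace of $L^1(M)$.*

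### 1.3 Method and tools

The outline of the linear argument follows [6]. One attaches a cap, continues a mixed Green kernel toward the diagonal, and uses its flux to improve a bound on the difference of the operators. Common bases for separately harmonic functions go back to [12], and matching points by means of solutions to [13]. No result of [6] is assumed.

The new ingredients are the energy estimate of §4, the iteration and finite-order argument of §5, and the contact-geometric argument of §7. The energy estimate is in the spirit of the Pestov identity [14].

Besides standard elliptic regularity, maximum principles and unique continuation, we use the following facts.

**(F1)** [15, Ch. VIII] Let $P$ be elliptic. Suppose that on a compact set $d\alpha\ne0$ and $\alpha$ has positive definite Hessian for a metric conformal to that of $P$. Then $\|e^{\tau\alpha}v\|\le C\|e^{\tau\alpha}Pv\|$ for large $\tau$ and $v$ supported in that set. This is uniform under small smooth perturbations of $P$.

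**(F2)** [16] A trace-free symmetric tensor field $a$ is *conformal Killing* if the trace-free symmetric part of $\nabla a$ vanishes. This system is overdetermined elliptic. On a connected manifold of dimension at least three, a solution that vanishes on an open set is zero.

**(F3)** [17] A conformal diffeomorphism of $M$ fixing $\partial M$ pointwise is the identity.

We also use the boundary factorization method of [18], recalled in §6. Unlabelled norms are $L^2$ norms.

## 2. Continuation of separate solutions

In §§2–5, $P=p^{ij}\partial_i\partial_j$ and $Q=q^{ij}\partial_i\partial_j$ are elliptic. Consider the system
$$P_xH=F,\qquad Q_y^tH=0,\qquad\text{where } F\in L^\infty_{\rm loc},\quad Q_y^tF=0. \tag{2.1}$$
Since $P_x+Q^t_y$ is elliptic, solutions belong to $C^1\cap H^2_{\rm loc}$, and differences of solutions have unique continuation.

On a product of smooth bounded domains, solving the Dirichlet problem for $P$ with $y$ as a parameter gives a particular solution. Extension problems inside such a product therefore reduce to $F=0$.

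**Lemma 2.1.** *Let $X'\Subset X$, $X_0\subset X$, $Y'\Subset Y$ and $Y_0\subset Y$ be bounded open sets. Suppose that solutions of $Pu=0$ in $X$ and of $Q^tv=0$ in $Y$ satisfy*
$$\|u\|_{X_0}\le C\|u\|_{X'}^{\vartheta}\|u\|_X^{1-\vartheta},\qquad \|v\|_{Y_0}\le C\|v\|_{Y'}^{\vartheta'}\|v\|_Y^{1-\vartheta'},$$
*with $\vartheta,\vartheta'\in(0,1)$ and $\vartheta+\vartheta'>1$. Let $H$ be an $L^2$ solution with $F=0$ on $(X\times Y')\cup(X'\times Y)$. Then there is a solution on $X_0\times Y_0$, of norm at most $C\|H\|$, which equals $H$ on $(X_0\cap X')\times Y_0$.*

*Proof.* Consider the restriction to $L^2(Y')$ of $L^2(Y)$ solutions of $Q^tv=0$. By interior regularity its nonzero singular values $\sigma_k$ decay faster than any power of $k$. Let $v_k$ be the corresponding orthonormal vectors. Elements of the kernel vanish on $Y_0$, by the second inequality. Put
$$u_k(x)=\sigma_k^{-2}\int_{Y'}H(x,y)v_k(y)\,dy.$$
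Then $Pu_k=0$ and $\|u_k\|_X\le\sigma_k^{-1}\|H\|$. For $x\in X'$ we have $u_k(x)=\int_YH(x,y)v_k(y)\,dy$, so $\|u_k\|_{X'}\le\|H\|$. Hence
$$\|u_k\|_{X_0}\|v_k\|_{Y_0}\le C\sigma_k^{\vartheta+\vartheta'-1}\|H\|,$$
and $\sum_k u_k(x)v_k(y)$ is the required solution. ∎

Call a function $\varphi(x,y)$ *convex at* $z_0$ if, at that point, $d_x\varphi\ne0$, $d_y\varphi\ne0$, and the Hessian of $\varphi$ is positive definite for some product metric whose factors are conformal to the metrics of $P$ and $Q$.

**Lemma 2.2.** *If $\varphi$ is convex at $z_0$, then any solution of (2.1) in $\{\varphi>\varphi(z_0)\}$ near $z_0$ extends to a neighborhood of $z_0$.*

*Proof.* We may assume $F=0$. Use normal coordinates in both factors, with $z_0=0$ and $\varphi(0)=0$. For some $c,\ell>0$ and nonzero vectors $a,b$,
$$\varphi\ge a\cdot x+b\cdot y+3c(|x|^2+|y|^2)\qquad(|x|,|y|\le\ell),$$
and (F1) applies to $\alpha=a\cdot x+c|x|^2$ on $\{|x|\le\ell\}$. Put $\tilde\alpha=\alpha+c|x|^2$. Choose $t>0$ small and then $0<\beta\ll t^2$. Set
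$$X=\{|x|<\ell,\ \tilde\alpha>-t\},\quad X'=\{|x|<\tfrac34\ell,\ \tilde\alpha>t\},\quad X_0=\{|x|<\tfrac12\ell,\ \alpha>-\beta\}.$$

Take a cutoff equal to one on $\{|x|\le\ell/2,\ -t+\beta\le\tilde\alpha\le t+\beta\}$ and supported in $\{|x|<2\ell/3,\ -t<\tilde\alpha<t+2\beta\}$. On the support of its gradient, one of the following holds:

- $\tilde\alpha\ge t+\beta$. Then $x$ lies in a compact subset of $X'$ and $|x|\gtrsim t$, so $\alpha\le t-2\beta$.
- $\tilde\alpha\le-t+\beta$. Again $|x|\gtrsim t$, so $\alpha\le-t-2\beta$.
- $|x|\ge\ell/2$. Then $\alpha\le-t-2\beta$, because $t$ is small.

The cutoff equals one on $X_0\setminus X'$. So (F1) and interior estimates give, for $Pu=0$,
$$\|u\|_{X_0}\le Ce^{\tau(t-\beta)}\|u\|_{X'}+Ce^{-\tau(t+\beta)}\|u\|_X.$$
Optimizing in $\tau$ gives the inequality of Lemma 2.1 with $\vartheta=(t+\beta)/2t>1/2$.

Do the same in $y$. The closure of $(X\times Y')\cup(X'\times Y)$ lies in $\{\varphi>0\}$, so Lemma 2.1 applies. The segment $\{(\sigma a,0):0<\sigma\le2t/|a|^2\}$ lies in $(X_0\times Y_0)\cap\{\varphi>0\}$ and ends in $X'\times Y_0$. By unique continuation along it, the new solution equals $H$ in $\{\varphi>0\}$ near $0$. ∎

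**Lemma 2.3.** *Let $\Sigma$ be closed in an open set $\Omega$ on which $F$ is given, and let $H$ solve (2.1) on $\Omega\setminus\Sigma$. Let $\varphi$ be smooth near $\Sigma$. Suppose that $\Sigma\cap\{\varphi\ge t\}$ is compact and that $\varphi$ is convex at each of its points. Suppose also that some vector field $Z$ near $\Sigma$ has $Z\varphi>0$, and that its forward flow never enters $\Sigma$ from outside. Then $H$ extends to $\Omega\setminus(\Sigma\cap\{\varphi\le t\})$.*

*Proof.* Put $\Sigma_a=\Sigma\cap\{\varphi\le a\}$. For $a\ge t$, an extension to $\Omega\setminus\Sigma_a$ is unique, since the flow joins each of its points to $\Omega\setminus\Sigma$. An extension exists for large $a$, and existence passes to decreasing limits of $a$.

Suppose it exists for some $a>t$. By Lemma 2.2, cover $\Sigma\cap\{\varphi=a\}$ by finitely many flow boxes of $Z$, all of the same small height in $\varphi$, each carrying a local extension. In a box, the forward flow from a point outside $\Sigma_a$ reaches $\{\varphi>a\}$ without meeting $\Sigma_a$. The flow also joins each point of an intersection of two boxes to $\{\varphi>a\}$ within that intersection. So the local extensions agree with $H$ and with each other, and $a$ can be decreased. ∎

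**Sequences.** These lemmas also apply to sequences of systems whose coefficients converge in $C^\infty_{\rm loc}$ and whose sources are locally uniformly bounded. A "solution" then means a sequence which, on each relatively compact open set, is eventually defined, solves the corresponding systems, and is bounded in $L^2$. Convexity refers to the limit operators. The proofs are unchanged, because all their sets and constants are uniform for large indices.

Negative curvature supplies convex functions.

**Lemma 2.4.** *Let $d>0$ be a Riemannian distance, smooth near $(x,y)$. Suppose that the sectional curvatures along the geodesic from $x$ to $y$ are at most $-\kappa<0$, where $\kappa d^2\le1/2$. Let $\Pi$ be parallel transport from $x$ to $y$, and let $\perp$ denote the component normal to the geodesic. Then $\varphi=d^2/2$ satisfies*
$$\operatorname{Hess}\varphi\big((\xi,\eta),(\xi,\eta)\big)\ge\tfrac12|\eta-\Pi\xi|^2+\tfrac12\kappa d^2|\eta^\perp|^2. \tag{2.2}$$
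*After a conformal change of the second factor, the Hessian at $(x,y)$ is at least $\frac1{12}\kappa d^2(|\xi|^2+|\eta|^2)$.*

*Proof.* Let $Y$ be the Jacobi field on $[0,1]$ with end values $\xi,\eta$. By the second variation formula, the Hessian is at least $\int_0^1(|Y'|^2+\kappa d^2|Y^\perp|^2)$. We have $\int|Y'|^2\ge|\eta-\Pi\xi|^2$ and $|Y^\perp|^2\ge\frac12|\eta^\perp|^2-\int|Y'|^2$. This gives (2.2).

Now multiply the second metric by $e^{2\sigma}$, where $\sigma(y)=0$ and $d\sigma(y)=-\frac\kappa4d_y\varphi$. This adds $\frac14\kappa d^2(|\eta|^2-2|\eta^\perp|^2)$ to the Hessian. The result is at least $\frac12|\eta-\Pi\xi|^2+\frac14\kappa d^2|\eta|^2$, which implies the claim. ∎

## 3. The local theorem and the first extension

Let $B$ be a ball about $0$, and assume $q^{ij}(0)=\delta^{ij}$. Let $O\subset B$ be an open set which near $0$ is one side of a smooth hypersurface through $0$. Let $G(x,y)$ satisfy
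$$Q_xG=Q_y^tG=\delta(x-y),\qquad|\partial_x^\alpha G|\le C_\alpha|x-y|^{2-n-|\alpha|}.$$
We treat two cases together:

- **(N)** $E=P-Q=e^{ij}\partial_i\partial_j$, with $\operatorname{tr}e=0$.
- **(L)** $P=Q$, and $E$ is multiplication by $V\in L^\infty(B)$.

**Theorem 5.** *Suppose $E=0$ on $O$. Suppose that a function $H$ on $B\times O$ vanishes on $O\times O$ and satisfies*
$$P_xH=-E_xG,\qquad Q_y^tH=0,\qquad|H|\le C|x-y|^{5/2-n}.$$
*Then $E=0$ near $0$.*

The proof occupies §§3–5. Extend $H$ by zero to $O\times B$. It then solves (2.1), with $F=-E_xG$, on the *cross* $(B\times O)\cup(O\times B)$.

Rescale by a small parameter $\mu$. Replace $H$ and $G$ by $\mu^{n-2}H(\mu x,\mu y)$ and $\mu^{n-2}G(\mu x,\mu y)$, and replace $p,q,V$ by $p(\mu x),q(\mu x),\mu^2V(\mu x)$. As $\mu\to0$, both operators tend to $\Delta$. After a rotation, $O$ tends to $\{x_n<0\}$.

**Lemma 3.1.** *Fix $\rho_0>0$. For small $\mu$, the rescaled $H$ continues to a solution near $\{|x|\le4,\ \rho_0\le|x-y|\le1\}$, which is zero for $x_n\le-1/4$. Its Sobolev $H^1$ norm on this set tends to zero with $\mu$.*

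*Proof.* Apply §2 to the functions $\mu^{-1/2}H$ along any sequence $\mu\to0$. They are locally bounded on the cross away from the diagonal. Their sources are locally bounded away from the diagonal.

*Step 1.* Fix $\bar x$ with $\bar x_n=0$. Let
$$Y=\{10<|y-\bar x|<40\},\qquad Y_0=\{15<|y-\bar x|<35\},$$
and let $Y'\Subset Y\cap\{y_n<0\}$ be a ball. A chain of three-ball inequalities gives the second inequality of Lemma 2.1, with some $\vartheta'>0$.

Let $X',X_0,X$ be the balls of radii $1,\ 1+2c',\ 3$ centered at $\bar x-(1+c')e_n$. Use (F1) with weight $|z|^{-2}$, where $z$ is the displacement from this center. The weight is strictly convex for the flat metric $|z|^{-4}dz^2$. We obtain the first inequality of Lemma 2.1, with $\vartheta\to1$ as $c'\to0$. Fix $c'$ with $\vartheta+\vartheta'>1$. Then $H$ continues to $B(\bar x,c')\times Y_0$.

The same holds for all dilates of this configuration about points of the plane. The continuations agree with each other and with $H$ on the cross. Indeed, unique continuation in $x$ applies, because a nonempty intersection of balls centered on the plane is convex and meets $\{x_n<0\}$.

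Thus $H$ extends to $\{x_n<c|x-y|\}$ off the diagonal, for some $c>0$. Exchanging the variables, it extends to $\{y_n<c|x-y|\}$. A point of the overlap outside the cross is joined to the cross, within the overlap, by moving the lower of $x,y$ vertically downward. So the two extensions agree.

*Step 2.* Let $d$ be the hyperbolic distance in the upper half-space, so that $\cosh d=1+|x-y|^2/(2x_ny_n)$. By Step 1 there is $d_*$ such that $H$ is defined, off the diagonal, outside
$$\Sigma=\{x_n>0,\ y_n>0,\ 0<d\le d_*\}.$$
Fix a point $o$. The function $b(x)=\log\cosh d(x,o)$ is proper and nonnegative, with bounded hyperbolic gradient and Hessian. Put $\varphi=d^2/2-\varepsilon b(x)$.

For $t>0$, the set $\Sigma\cap\{\varphi\ge t\}$ is compact. By Lemma 2.4, $\varphi$ is convex there if $\varepsilon>0$ is small in terms of $t$ and $d_*$. Apply Lemma 2.3 with $Z=\nabla_yd$. On the part of $\Sigma$ that remains, with $|x|\le5$, we have
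$$|x-y|\le Cx_n\sqrt{t+\varepsilon b(x)}\le C'\sqrt{t+\varepsilon}.$$
Choose $t$ and $\varepsilon$ so that this is less than $\rho_0$. Interior estimates then give the bound $O(\mu^{1/2})$ for the norm of $H$. ∎

Now move the origin to $-\frac54e_n$. For a large $N=N(n)$ and any $\mu_0>0$, we may assume:

- $p$ and $q$ are within $\mu_0$ of the identity in $C^N(B_5)$, and $|V|\le1$;
- $E=0$ on $B_1$, and $H(x,y)=0$ for $|x|<1$;
- $H$ is defined on $\{|x|<2,\ \rho_0<|x-y|<1\}$ and is as small there as we wish.

It suffices to prove that $E=0$ on $B_{4/3}$.

**The flux.** Suppose that $H(x,\cdot)$ is defined on an annulus about $x$, and that $Qu=0$ in the ball bounded by its outer sphere. Let $\chi$ be a cutoff in that ball, equal to one near $x$, with $d\chi$ supported in the annulus. Put
$$\mathcal Fu(x)=\int H(x,y)\,Q(\chi u)(y)\,dy.$$
This does not depend on $\chi$, because $Q_y^tH=0$. Since $\int G(x,y)Q(\chi u)(y)\,dy=(\chi u)(x)$, we have
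$$P\mathcal Fu=-Eu,\qquad\mathcal Fu=0\ \text{ on }B_1. \tag{3.1}$$
In case (N), affine functions satisfy $Qu=Eu=0$. Unique continuation therefore gives
$$\mathcal Fu=0\quad\text{for affine }u. \tag{3.2}$$

## 4. The energy estimate

Let $\theta<1/100$ be a power of $1/2$. For small $\rho>0$ put
$$\Lambda=\theta^{-6},\qquad\delta=\frac1{8(n+6)},\qquad A=\rho^{-\delta}.$$
Constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $n$. Constants $C_\theta$ may also depend on $\theta$. We choose first $\theta$, then $\mu_0$, and then take $\rho$ small.

Write $\mathsf D=\partial_x+\partial_y$. For a set $S$ of pairs $(x,y)$, define
$$\mathcal E_A(S)=\iint_S\frac{|\mathsf DH|^2+A^2H^2}{|x-y|^2}\,dx\,dy.$$
Let $r(x)$ be a positive multiple of $e^{-A/|x|}$ with $r>2\Lambda\rho$ on $|x|=2$. In this section $3/4<|x|<2$, and $r$ without an argument means $r(x)$. Set
$$\mathcal T=\{r\le2\Lambda\rho,\ \theta^5r<|x-y|<32r\},\qquad
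\mathcal T_{\rm out}=\mathcal T\cap\{|x-y|>r\ \text{ or }\ r>\Lambda\rho\}.$$

**Lemma 4.1.** *Suppose that $H$ solves (2.1) on $\mathcal T$ and vanishes for $|x|<1$. Suppose that $e=p-q$ satisfies $|e|+|\nabla e|\le r^2$ where $r\le2\Lambda\rho$. Then*
$$\iint_{r\le\Lambda\rho,\ \theta^4r/2<|x-y|<4r}\frac{|\mathsf DH|^2+A^2H^2}{r^2}\,dx\,dy\le C\mathcal B,\qquad \mathcal B:=\mathcal E_A(\mathcal T_{\rm out})+\|F\|^2_{\mathcal T}.$$
*The constant $C$ is independent of $\theta$.*

No bound on $H$ at the inner edge of the tube is assumed.

*Proof.* **Geometry.** Let $g=(q^{ij})^{-1}$, $\psi=-\log r$, $\tilde g=r^{-2}g$ and $\varepsilon=Ar$. On $\mathcal T$ we have $\varepsilon^2\le r\ll1$. The sectional curvature of $\tilde g$ on a plane $\pi$ is
$$r^2\big(\sec_g(\pi)-\operatorname{tr}_\pi\nabla^2\psi-|(\nabla\psi)^{\perp\pi}|^2\big).$$
For $h=1/|x|$ in the Euclidean metric,
$$\operatorname{tr}_\pi\nabla^2h=|x|^{-3}-3|x|\,|(\nabla h)^{\perp\pi}|^2.$$
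So for $g$ we have $\operatorname{tr}_\pi\nabla^2h\ge c-C|(\nabla h)^{\perp\pi}|^2$. Since $\psi=Ah+\text{const}$, for large $A$ we obtain
$$\sec_{\tilde g}\le-cAr^2,\qquad \Delta_{\tilde g}\psi=r^2\big(\Delta_g\psi+(n-2)|\nabla\psi|_g^2\big)\ge c\varepsilon^2. \tag{4.1}$$

Let $d$ and $\Pi$ be the distance and parallel transport of $\tilde g$, and put $\varphi=d^2/2$. The ratio of $d$ to $|x-y|/r$ lies in $[0.9,1.1]$. The curvature of $\tilde g$ and its first several covariant derivatives are $O(\varepsilon^2)$. Hence, in $\tilde g$-normal coordinates, $\varphi$ and $\Pi$ differ from their Euclidean values by $O(\varepsilon^2)$ in $C^2$.

Define
$$K=(r(x)r(y))^{(n-2)/2}H,\qquad \nabla^hK=\Pi\nabla_xK+\nabla_yK.$$
Derivatives, norms and integrals involving $K$ refer to $\tilde g\oplus\tilde g$. In the original coordinates $\Pi=I+O(A|x-y|)$. So, as a covector at $x$, $\nabla^hK$ equals
$$(r(x)r(y))^{(n-2)/2}\big(\mathsf DH+O(A|H|+A|x-y||\partial_yH|)\big). \tag{4.2}$$
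Caccioppoli's inequality in $y$ bounds $|x-y||\partial_yH|$ in $L^2$ by $H$ on slightly larger shells. Thus $\int(|\nabla^hK|^2+\varepsilon^2K^2)$ and $\iint r^{-2}(|\mathsf DH|^2+A^2H^2)$ control each other after a slight enlargement of the shells.

Put $d_0=\theta^4/8$ and $w=\zeta(x)\chi(d)$, where $0\le\zeta,\chi\le1$ and:

- $\chi=1$ for $d\le8$, and $\chi=0$ for $d\ge12$;
- $\zeta=1$ for $r\le\Lambda\rho$, $\zeta=0$ for $r\ge2\Lambda\rho$, and $|d\zeta|_{\tilde g}\lesssim\varepsilon$.

All integrals below are over $\{d\ge d_0\}$. By (4.2) and Caccioppoli's inequality,
$$\int_{\operatorname{supp}dw}\big(|\nabla^hK|^2+\varepsilon^2|\nabla K|^2+\varepsilon^2K^2\big)\lesssim\mathcal B, \tag{4.3}$$
and it suffices to prove that $\int w(|\nabla^hK|^2+\varepsilon^2K^2)\lesssim\mathcal B$.

**The ultrahyperbolic identity.** The contravariant tensor $\tilde e=r^2e$ is $O(r^2)$ in the $C^1$ norm of $\tilde g$. The conformal transformation law of the Laplacian gives
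$$\begin{aligned}\tilde\Delta_yK&=O(r|\nabla_yK|+\varepsilon^2|K|),\\
\tilde\Delta_xK+\operatorname{div}_x(\tilde e\,d_xK)&=O(r|\nabla_xK|+\varepsilon^2|K|+r^n|F|).\end{aligned} \tag{4.4}$$
Introduce the indefinite tensor
$$\mathbf G=(\tilde g^{-1}+\tilde e)\oplus(-\lambda\tilde g^{-1}),\qquad\lambda=1+\tilde e(d_x\varphi,d_x\varphi)/d^2.$$
The factor $\lambda$ is chosen so that $\mathbf G(d\varphi,d\varphi)=0$ exactly. The tensor $\mathbf G$ differs from the parallel tensor $\tilde g^{-1}\oplus(-\tilde g^{-1})$ by $O(r^2)$, and $|\nabla\mathbf G|\le C_\theta r^2$. Put
$$\Xi=\mathbf G\,d\varphi,\qquad T=(\Xi K)\,\mathbf G\,dK-\tfrac12\mathbf G(dK,dK)\,\Xi.$$
Then $T\varphi=(\Xi K)^2\ge0$. Direct differentiation gives
$$\operatorname{div}T=\operatorname{div}(\mathbf G\,dK)\,\Xi K+\operatorname{Hess}\varphi(\mathbf G\,dK,\mathbf G\,dK)-\tfrac12\mathbf G(dK,dK)\operatorname{div}\Xi+O(|\nabla\mathbf G||\nabla K|^2).$$

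We have $\Pi\nabla_x\varphi=-\nabla_y\varphi$ and $\tilde\Delta_x\varphi-\tilde\Delta_y\varphi=O(\varepsilon^2)$. Together with (4.4) and $\varepsilon^2\le r$, this gives
$$\begin{gathered}|\Xi K|\lesssim|\nabla^hK|+r^2|\nabla K|,\qquad |\mathbf G(dK,dK)|\lesssim(|\nabla^hK|+r^2|\nabla K|)|\nabla K|,\\
|\operatorname{div}\Xi|\lesssim r,\qquad|\operatorname{div}(\mathbf G\,dK)|\lesssim r|\nabla K|+r|K|+r^n|F|.\end{gathered}$$
Apply (2.2) to $(\nabla_xK,-\nabla_yK)$, and use $|\nabla_xK|\le|\nabla^hK|+|\nabla_yK|$. For small $\rho$ we get
$$\operatorname{div}T\ge\tfrac14|\nabla^hK|^2+cAr^2d^2|\nabla_y^\perp K|^2-C_\theta r^2(|\nabla_yK|^2+K^2)-Cr^{2n}F^2.$$

Since $T\varphi\ge0$, the outward flux of $wT$ through the inner boundary $d=d_0$ is nonpositive. Hence $\int\operatorname{div}(wT)\le0$. Also $|Tw|\lesssim|\nabla^hK|^2+\varepsilon^2|\nabla K|^2$. By (4.3),
$$\int w\big(|\nabla^hK|^2+Ar^2d^2|\nabla_y^\perp K|^2\big)\le C\mathcal B+C_\theta\int wr^2(|\nabla_yK|^2+K^2). \tag{4.5}$$
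It remains to absorb the last term.

**A Hardy inequality.** Let $Z=(\nabla\psi(x),\Pi\nabla\psi(x))$, with the gradient taken in $\tilde g$. Then $Zd=0$, $|ZK|\lesssim\varepsilon|\nabla^hK|$ and $|Zw|\lesssim\varepsilon^2$. By (4.1),
$$\operatorname{div}Z=\Delta_{\tilde g}\psi+O(\varepsilon^3)\ge c\varepsilon^2.$$
Integrating $\operatorname{div}(wK^2Z)$ produces no boundary term and gives
$$\int w\varepsilon^2K^2\lesssim\int w|\nabla^hK|^2+\mathcal B. \tag{4.6}$$

**The radial derivative.** Fix $x$. Let $Y=m(d)\nabla_yd$, where $m(d)=d-d_0$ near $d_0$ and $m=0$ for $d\ge2$. In the $y$ variable,
$$\operatorname{div}\big((YK)\nabla_yK-\tfrac12|\nabla_yK|^2Y\big)=\tilde\Delta_yK\cdot YK+\tfrac12m'\big(|\partial_dK|^2-|\nabla_y^\perp K|^2\big)+\mathrm{Err},$$
with $|\mathrm{Err}|\le C_\theta|m||\nabla_yK|^2$. The integral of the left side is zero.

In a thin collar of $d=d_0$, of width depending on $\theta$, the gradient terms containing $m$ can be absorbed. Outside that collar we use Caccioppoli's inequality. With (4.4), this yields
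$$\int_{d\le12}|\nabla_yK|^2\le C_\theta\int_{d\le8}|\nabla_y^\perp K|^2+C_\theta\int_{d\le16}K^2.$$
Multiply by $\zeta r^2$ and integrate in $x$. Since $r^2=A^{-2}\varepsilon^2$, the last term of (4.5) is at most
$$C_\theta\int wr^2|\nabla_y^\perp K|^2+C_\theta A^{-2}\Big(\int w\varepsilon^2K^2+\mathcal B\Big).$$
For large $A$, (4.6) lets us absorb this into (4.5). Then (4.5) and (4.6) prove the lemma. ∎

**Lemma 4.2.** *In case (N), assume also (3.2). If $\mu_0$ is small in terms of $\theta$, then*
$$\mathcal E_A\big(\{r\le\Lambda\rho,\ \theta r<|x-y|<2\theta r\}\big)\le C\theta\,\mathcal B.$$

*Proof.* Let $\mathcal A=\{\theta^4<|z|<2\}$, and fix $\chi\in C_c^\infty(B_2)$ equal to one on $B_1$. Every $f\in H^2(\mathcal A)$ satisfies
$$\|f\|^2_{\theta<|z|<2\theta}\le C\theta^3\|f\|_{\mathcal A}^2+C_\theta\Big(\|\Delta f\|_{\mathcal A}^2+\Big|\int f\Delta\chi\Big|^2\Big). \tag{4.7}$$
To prove this, subtract a Newtonian potential and a multiple of $|z|^{2-n}$. This reduces to a harmonic $f$ with zero flux. Write $f=f_++f_-$, where $f_+$ contains the modes $|z|^kY_k$ with $k\ge0$, and $f_-$ the modes $|z|^{2-n-k}Y_k$ with $k\ge1$.

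On each dyadic shell, $\|f_\pm\|\le C\|f\|$, because the angle between the two radial profiles is bounded below uniformly in $k$. Compare $f_+$ with the outermost shell and $f_-$ with the innermost shell. The squared norms gain factors $\theta^n$ and $\theta^{3(n-2)}$, and both are at most $\theta^3$. This proves (4.7).

Now fix $x$ and the number $r=r(x)$. Apply (4.7) to $H(x,x+rz)$ and to $(\mathsf D_lH)(x,x+rz)$. In the $z$ variable,
$$\partial_{ij}(q^{ij}H)=0,\qquad\int q^{ij}H\,\partial_{ij}\chi\,dz=0.$$
The second identity is $\mathcal F1=0$. Differentiate in $x$, keeping the number $r$ fixed. We get the same two identities with $q^{ij}H$ replaced by $q^{ij}\mathsf D_lH+(\partial_lq^{ij})H$.

By interior estimates, the error terms in (4.7) are therefore at most $C_\theta\mu_0^2\|H\|^2$ and $C_\theta\mu_0^2(\|\mathsf DH\|^2+\|H\|^2)$ respectively, with norms over $\theta^4/2<|z|<4$. Choose $C_\theta\mu_0^2\le\theta^3$. Integrate in $x$, use Lemma 4.1, and note that $|x-y|^{-2}\le\theta^{-2}r^{-2}$ on the shell in question. ∎

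## 5. Proof of Theorem 5

Suppose that $H$ is defined on $\{|x|<R,\ \rho<|x-y|<1\}$, where $3/2\le R\le2$. Let $\mathcal M$ be the energy $\mathcal E_1$ of this set, and assume it is finite. In case (N), assume $\mathcal M\le\rho^{-1/4}$. We shall establish the same statements for
$$R'=R-\rho^{\delta/2},\qquad\rho'=\rho^2.$$
Lemma 3.1 supplies them for $R=2$ and an arbitrarily small $\rho_0$. If $\rho_0$ is small, the successive radii $R_j$ stay above $3/2$.

### The shells

For $k\in\mathbb Z$, put $r_k=2^{-k}e^{-A/|x|}$. Let $k_*$ be the largest $k$ such that $r_k\ge2\Lambda\rho$ on $|x|=R-1/A$. Inside $\Omega=\{|x|<R,\ 0<|x-y|<1\}$ define
$$\Sigma_k=\{|x|\ge1,\ |x-y|\le\min(\rho,\theta r_k)\},\qquad \mathsf E_k=\mathcal E_A(\Sigma_{k-1}\setminus\Sigma_k).$$
For very negative $k$, the function $H$ is already defined on $\Omega\setminus\Sigma_k$, and $\mathsf E_k=0$. At most $A$ of the shells $\Sigma_{k-1}\setminus\Sigma_k$ with $k\le k_*$ are nonempty.

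We proceed by induction on $k\le k_*$. Suppose that $H$ is defined on $\Omega\setminus\Sigma_{k-1}$, and use the notation of §4 with $r=r_k$. The set $\mathcal T_{\rm out}$ is covered by $\{|x|<1\}$, $\{|x-y|>\rho\}$ and five earlier shells. Hence
$$\mathcal E_A(\mathcal T_{\rm out})\le5\sup_{j<k}\mathsf E_j+A^2\mathcal M. \tag{5.1}$$
In case (N), the induction hypothesis also includes $\mathsf E_j\le A^2\rho^{-1/4}$ for $j<k$.

**Step 1: the coefficients are close in case (N).** Solve $Qu_a=0$ in $B_4$, with boundary values running through a basis of the homogeneous harmonic quadratic polynomials. For small $\mu_0$, the $u_a$ are close to these polynomials in a high $C^k$ norm. Since $\operatorname{tr}e=0$, the entries of $e$ are combinations of the functions $Eu_a$, with coefficients bounded in $C^1$.

Let $|x_0|\ge1$ and $r_0:=r(x_0)\le2\Lambda\rho$. Put $\ell=(r_0/2\Lambda)^\delta\le1/A$. Then $B(x_0,\ell)\subset B_R$, and $r$ is comparable to $r_0$ on this ball. By (3.2), we may subtract from $u_a$ its affine Taylor polynomial at $x$. Therefore
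$$|\mathcal Fu_a(x)|\lesssim\int_{r<|x-y|<2r}|H|\,dy.$$
The induction hypothesis now gives
$$\|\mathcal Fu_a\|_{B(x_0,\ell)}\lesssim r_0^{n/2+1}\rho^{-1/8}\le C_\theta r_0^{n/2+7/8}.$$

Convolve the identity $Eu_a=-P\mathcal Fu_a$ with a kernel of scale $\ell$, of integral one and with sufficiently many vanishing moments. Move the derivatives onto the kernel. The functions $Eu_a$ have uniformly bounded derivatives of high order. So for $N(n)$ large,
$$|e(x_0)|+|\nabla e(x_0)|\le C_\theta\big(\ell^{-3-n/2}r_0^{n/2+7/8}+\ell^{n/\delta}\big)\le C_\theta r_0^{n/2+13/16}.$$
For small $\rho$ this implies
$$|e|+|\nabla e|\le r^{(n+1)/2}\le r^2\qquad\text{where }r\le2\Lambda\rho. \tag{5.2}$$
Consequently $\|F\|_{\mathcal T}^2\le C_\theta\int_{r\le2\Lambda\rho}|e|^2r^{-n}dx\le1$.

**Step 2: extension, in both cases.** The set $\Sigma_{k-1}\cap\{d\ge\theta^5/2\}$ is compact, and on it $r\le\Lambda\rho$ and $d\le1$. By (4.1) and Lemma 2.4, the Hessian of $d^2/2$ there is at least $cAr^2\theta^{10}$, after a conformal change in $y$.

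Replace $\tilde g$ in the first factor by $r^{-2}(p^{ij})^{-1}$. In case (N) this changes the Hessian by $O(r^2)$, by (5.2). In case (L) it changes nothing. So $d^2/2$ is convex on this set when $A$ is large. Lemma 2.3, with $Z=(y-x)\cdot\partial_y$, extends $H$ to $\mathcal T\cup(\Omega\setminus\Sigma_k)$.

**Step 3: the bound.** In case (N), Lemma 4.2 and (5.1) give
$$\mathsf E_k\le C\theta(6A^2\rho^{-1/4}+1)\le A^2\rho^{-1/4},$$
once $\theta$ is fixed with $7C\theta\le1$. This closes the induction.

In case (L), we have $r_k\ge\rho e^{-A}$ for $|x|\ge1$, so $\|F\|_{\mathcal T}^2\le e^{CA}$. Lemma 4.1 gives
$$\mathsf E_k\le C_\theta\big(\sup_{j<k}\mathsf E_j+A^2\mathcal M+e^{CA}\big).$$
There are at most $A$ nonempty shells, so
$$\mathcal E_1(\Omega\setminus\Sigma_{k_*})\le e^{C_\theta A}(\mathcal M+1). \tag{5.3}$$

Finally, for $1\le|x|<R'$ we have $r_{k_*}\le4\Lambda\rho\exp(-c\rho^{-\delta/2})\le\rho^2$. So $H$ is defined on the set corresponding to $(R',\rho')$, with finite energy. In case (N) that energy is at most $(1+A^3)\rho^{-1/4}\le(\rho')^{-1/4}$. The iteration therefore continues indefinitely.

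### Conclusion in case (N)

By (5.2) with $k=k_*$, we have $|e|\le\rho_j^4$ on $B_{3/2}$ for every $j$. Hence $E=0$ there.

### Conclusion in case (L)

Now $H$ is defined for $|x|<3/2$ and $0<|x-y|<1$. Since $A_{j+1}=A_j^2$, estimate (5.3) bounds the energy after stage $j$ by $e^{CA_j}$. For $1\le|x|<4/3$, that stage has $r_{k_*}\le t_j:=e^{-cA_j}$. Thus, with $C_0$ independent of $j$,
$$\iint_{|x|<4/3,\ t_j<|x-y|<2t_j}H^2\le t_j^{-C_0}.$$
As $\sum t_j<\infty$, for almost every $x$ the inner integral is $O_x(t_j^{-C_0-1})$. Computing the flux on these shells, we find an $m$ with the following property: for almost every $x\in B_{4/3}$, we have $\mathcal Fu(x)=0$ for every local solution $u$ whose $m$-jet at $x$ is zero.

The finite jets of solutions of $Qu=0$ are freely parametrized by the $g$-trace-free symmetric parts of the derivatives $\nabla^ku$. Indeed, the equation determines the traces. All the remaining values are attained, as one sees by solving Dirichlet problems on a tiny ball with harmonic polynomial data. Hence on $B_{4/3}$
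$$\mathcal Fu=\sum_{k=0}^m\langle a_k,\nabla^ku\rangle,$$
with uniquely determined trace-free symmetric tensors $a_k$. Locally they are smooth combinations of finitely many functions $\mathcal Fu_i$. So they belong to $H^2_{\rm loc}$, and they vanish on $B_1$.

Insert this formula in $Q\mathcal Fu=-Vu$. Commute $Q$ past the derivatives and use $Qu=0$. The only term of order $m+1$ in $u$ is $2\langle\nabla a_m,\nabla^{m+1}u\rangle$. Therefore $a_m$ is conformal Killing. By (F2) it is smooth, and it is zero.

Repeating this down to $m=0$ gives $\mathcal F=0$. Taking $u=1$ shows that $V=0$ on $B_{4/3}$. ∎

## 6. The linear theorems

**Lemma 6.1.** *Let $L$ be admissible on $M$, let $W\subset M^\circ$ be nonempty and open, and let $S\subset M$ be finite. Let $u$ be smooth, with $u=0$ on $\partial M$ and $Lu=0$ on $\partial M\cup S$. Then for some $h\in C_c^\infty(W\setminus S)$, the Dirichlet solution $L^{-1}h$ has the same 2-jet as $u$ on $S$.*

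*Proof.* Let $\ell$ be a linear functional on 2-jets at $S$ which annihilates all these solutions, and let $G$ be the Green kernel. The function $y\mapsto\ell(G(\cdot,y))$ solves the transposed equation on the connected set $M^\circ\setminus S$ and vanishes on $W\setminus S$. Hence it is zero.

So $\ell(L^{-1}h)=0$ for every $h\in C_c^\infty(M^\circ\setminus S)$. The function $Lu$ is a $C^{1/2}$ limit of such $h$. Schauder estimates give $\ell(u)=0$, and finite-dimensional duality finishes the proof. ∎

### Proof of Theorem 3

**Boundary jets.** Work near a point of $\Gamma$, with common boundary coordinates $x^\alpha$, $\alpha<n$. For each $j$, solve the formal Cauchy problem and apply Borel's lemma. This gives functions $u_0,\dots,u_n$ such that $L_ju_i$ vanishes to infinite order on the boundary, with Cauchy data
$$(u_0,\mathcal N_ju_0)=(1,0),\qquad(u_\alpha,\mathcal N_ju_\alpha)=(x^\alpha,0),\qquad(u_n,\mathcal N_ju_n)=(0,-1).$$
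Conjugate $L_j$ by $u_0$, use $u_i/u_0$ as coordinates, and divide by the coefficient of $\partial_n^2$. Extend the two multipliers positively over $M_j$. Then $\mathcal N_j=-\partial_n$ and, up to flat terms,
$$L_j=\partial_n^2+B_j\partial_n+C_j,\qquad B_j=2b_j^\alpha\partial_\alpha,\quad C_j=g_j^{\alpha\beta}\partial_\alpha\partial_\beta.$$

As in [18], the map $f\mapsto\partial_nu_j^f$ equals $\mathcal A_j(0)$ modulo smoothing. Here $\mathcal A_j(x_n)$ is the classical first-order tangential operator that solves
$$\partial_n\mathcal A_j+\mathcal A_j^2+B_j\mathcal A_j+C_j=0$$
modulo smoothing. Its principal symbol $a$ is the root of $a^2+2i(b_j\cdot\xi)a-g_j(\xi,\xi)=0$ with negative real part.

Suppose that $L_1-L_2=x_n^ke^{il}(x')\partial_i\partial_l+O(x_n^{k+1})$. Note that $e^{nn}=0$. Put $\zeta=(i\xi,a)$. If $k=0$, equality of the principal symbols gives $e(\zeta,\zeta)=0$.

If $k\ge1$, subtract the two Riccati equations. By induction on $l\le k$, the term of degree $1-l$ in the symbol of $\mathcal A_1-\mathcal A_2$ is
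$$(-1)^{l+1}\frac{k!}{(k-l)!}\,\frac{x_n^{k-l}\,e(\zeta,\zeta)}{(2a+2ib\cdot\xi)^{l+1}}+O(x_n^{k-l+1}).$$
Indeed, only the term $\partial_n(\mathcal A_1-\mathcal A_2)$ lowers the order of vanishing. Taking $l=k$ gives $e(\zeta,\zeta)=0$ again.

The imaginary part of this identity gives $e^{n\alpha}=0$, and the real part then gives $e^{\alpha\beta}=0$. So $L_1$ and $L_2$ agree to infinite order on a patch $\Gamma_0$.

**The cap.** Attach $W=\{-\epsilon\chi(x')<x_n<0\}$ to both manifolds, where $0\le\chi\in C_c^\infty(\Gamma_0)$ has connected nonempty positivity set. Extend both operators by the same coefficients. For small $\epsilon$ they remain admissible on the enlarged manifolds $\hat M_j$. Let $G_j$ be their Green kernels.

Fix a ball $W_0\Subset W$, and put $U_j^h=L_j^{-1}h$ for $h\in C_c^\infty(W_0)$. The trace $f$ of $U_1^h$ on $\partial M_1$ belongs to $C_c^\infty(\Gamma_0)$. The Cauchy data match, so gluing $U_1^h|_W$ to $u_2^f$ produces $U_2^h$. Thus $U_1^h=U_2^h$ on $W$.

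**Matching.** Call $x\in\hat M_1^\circ$ *matched* if near $x$ there are a local diffeomorphism $\Phi$ into $\hat M_2^\circ$ and positive smooth functions $c,\lambda$ that satisfy the operator identity in (1.2) and
$$U_2^h\circ\Phi=c\,U_1^h\qquad\text{for all }h.$$
By Lemma 6.1, these objects are unique and $\Phi$ is injective. Let $\mathcal O$ be the component of the matched set that contains $W$.

Transport $G_2$ to $\mathcal O\times\mathcal O$ by the operator identity. The result equals $G_1$ for $y\in W_0$. By unique continuation in $y$, it equals $G_1$ on $\mathcal O\times\mathcal O$.

Suppose $\mathcal O\ne\hat M_1^\circ$. Choose a coordinate ball $O\subset\mathcal O$ that touches $\partial\mathcal O$ at an interior point $x_0$. Take $x_k\to x_0$ in $O$ with $\Phi(x_k)\to x'\in\hat M_2$. Since $\Phi$ is injective and is the identity on $W$, neither $x_0$ nor $x'$ lies in $W$.

By Lemma 6.1, choose $h_0$ with $U_1^{h_0}(x_0)>0$ such that $U_2^{h_0}(x')\ne0$ if $x'$ is interior, and $dU_2^{h_0}(x')\ne0$ otherwise. In either case, all quotients $U_2^h/U_2^{h_0}$ are smooth near $x'$. Choose $h_1,\dots,h_n$ so that
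$$z_1=(U_1^{h_i}/U_1^{h_0})_{i=1}^n$$
is a chart centered at $x_0$, in which the principal matrix of $L_1$ at $x_0$ is the identity. Define $z_2$ by the same formula.

The smooth map $\Psi=z_1^{-1}\circ z_2$ equals $\Phi^{-1}$ near $\Phi(x_k)$ for large $k$. By continuity, $d\Psi(x')$ is conformal or zero, and
$$d(U_2^h/U_2^{h_0})(x')=d(U_1^h/U_1^{h_0})(x_0)\circ d\Psi(x').$$
By Lemma 6.1, the left side is nonzero for some $h$. So $dz_2(x')$ is invertible.

If $x'$ were a boundary point, the equations $L_2(U_2^{h_0}z_2^i)=L_2U_2^{h_0}=0$ at $x'$ would make every $dz_2^i$ orthogonal to $dU_2^{h_0}$. This is impossible. Hence $x'$ is interior and $z_2$ is a chart. By connectedness, $\Phi=\Psi^{-1}$ on $O$ near $x_0$.

In the charts $z_j$, conjugate $L_j$ by $U_j^{h_0}$. The resulting operators annihilate affine functions, so they have no lower-order terms. Call the first one $Q$. Multiply the second by a positive function to obtain $P$ with $\operatorname{tr}p=\operatorname{tr}q$. Then $P=Q$ on $O$. The transported Green kernels, $G$ for $Q$ and $\tilde G$ for $P$, agree on $O\times O$.

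Put $H=\tilde G-G$ on $B\times O$, where $B$ is a small ball. Then $P_xH=-(P-Q)_xG$ and $Q^t_yH=0$. The source is bounded, because $P-Q$ vanishes to infinite order at every $y\in O$. For $y\in O\cap\frac12B$, the function $H(\cdot,y)$ is uniformly bounded on $\partial B$. By the maximum principle it is uniformly bounded in $B$.

Theorem 5 gives $P=Q$ near $0$. The quotients $U_j^h/U_j^{h_0}$ then agree on a fixed ball about $0$, by unique continuation. So $x_0$ is matched, which is a contradiction.

**Conclusion.** Every interior point is matched. Exchanging the two manifolds shows that $\Phi$ is bijective. It is the identity on $W$, so it maps $M_1^\circ$ onto $M_2^\circ$.

For $f\in C_c^\infty(\Gamma)$, the solutions $c^{-1}u_2^f\circ\Phi$ and $u_1^f$ have equal Cauchy data where the cap is attached, so they coincide. Undoing the initial normalization gives (1.2). It also shows that $\Phi,c,\lambda$ are smooth up to that part of $\Gamma$, with $\Phi=\mathrm{id}$ and $c=1$ there.

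By Lemma 6.1, the second identity in (1.2) determines $\Phi$ and $c$. They are therefore independent of where the cap was placed, and the boundary assertions hold on all of $\Gamma$. ∎

### Proof of Theorem 4

Attach a small cap $W$ along $\Gamma$. Extend $L$ admissibly and extend $V$ by zero. Put
$$H(x,y)=-\int G(x,z)V(z)G(z,y)\,dz.$$
By hypothesis, $H=0$ on $W\times W$. Let $\mathcal O$ be the component of $\hat M^\circ\setminus\operatorname{supp}V$ that contains $W$. Unique continuation in each variable gives $H=0$ on $\mathcal O\times\mathcal O$.

Suppose that $\mathcal O$ has an interior boundary point. Choose one that is touched by a ball $O\subset\mathcal O$. For $y\in O$ we have $L_xH=-VG$ and $L^t_yH=0$. The bound $|G|\le C|x-y|^{2-n}$ gives $|H|\le C|x-y|^{5/2-n}$.

Remove the lower-order terms of $L$ as above, by a conjugation and a change of coordinates. Case (L) of Theorem 5 shows that $V=0$ near the point, which is a contradiction. Hence $V=0$. The density statement follows from the Hahn–Banach theorem. ∎

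## 7. The quasilinear problem

### Linearization

At $u_j^f$, put $\sigma_j=\partial_pJ_j$ and $b_j=\partial_sJ_j$. The linearized operator and its transpose are
$$L_jv=\operatorname{div}(\sigma_j\,dv+b_jv),\qquad L_j^tw=\operatorname{div}(\sigma_j^Tdw)-b_j\cdot dw.$$
The transpose has no zeroth-order term. By the maximum principle and Hopf's lemma, both operators are admissible and $L_j$ has a positive Poisson kernel.

Consequently $u_j^f$ depends smoothly on parameters in $f$. Its derivative $v_j^h$ in the direction $h$ solves $L_jv=0$ with boundary value $h$, and it is positive when $h>0$.

Apply Lemma 6.1 on a slightly larger manifold that contains $M$ in its interior, with sources outside $M$. It shows that solutions of each of these linear equations have arbitrary 2-jets at finitely many points of $M$, subject only to the equation.

### The accessible set

Suppose that $(f,x)$ is accessible through $f_t$, $0\le t\le1$. Let $h$ be small and $x'$ close to $x$. Since $v_1^1>0$, the implicit function theorem gives constants $c(t)$ such that $(f+h,x')$ is accessible through $f_t+th+c(t)$. So accessibility is an open condition, and the jet property shows that $\mathcal R$ is open. By definition, each fiber $\{p:(x,s,p)\in\mathcal R\}$ is path connected and contains $0$.

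If $\mathcal U=C^\infty(\partial M)$, then $u_1^f$ is monotone in $f$. Hence $u_1^{tf+c}(x)$ increases strictly from $-\infty$ to $\infty$ with $c$. A path $tf+c(t)$ therefore makes every pair $(f,x)$ accessible. This proves the assertions about $\mathcal R$ in §1.2.

### Proof of Theorem 1

**Step 1: one diffeomorphism for each boundary value.** Differentiate $N_1=N_2$ at $f$ and use Green's formula. It follows that the maps $w|_{\partial M}\mapsto\nu\cdot\sigma_j^Tdw$ of the two transposed equations agree. Theorem 3 gives a diffeomorphism $\Phi=\Phi^f$ of $M$. Constants solve both transposed equations, so $c=1$. Treating the operators as density valued, we obtain
$$\Phi^*(L_2^tw)=\lambda L_1^t(w\circ\Phi),\qquad w_2\circ\Phi=w_1,$$
where $w_1,w_2$ are transposed solutions with equal boundary values.

Their boundary gradients are arbitrary, so equality of the Neumann data gives
$$(\Phi^*\sigma_2)\nu=\sigma_1\nu\quad\text{on }\partial M. \tag{7.1}$$
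The principal parts satisfy $\Phi^*\sigma_2^{\rm sym}=\lambda\sigma_1^{\rm sym}$, so $\lambda=1$ on $\partial M$. Transposing, we get
$$\Phi^*(L_2v)=L_1(\lambda\,v\circ\Phi),\qquad v_1^h=\lambda\,v_2^h\circ\Phi. \tag{7.2}$$

Finitely many transposed solutions embed $M$ in a Euclidean space, and this persists for nearby $f$. The identity $w_2\circ\Phi=w_1$ thus shows that $\Phi^f$ depends smoothly on parameters in $f$. So does $\lambda$.

**Step 2: these diffeomorphisms come from a contact transformation.** Fix $x\in M^\circ$ and a smooth finite-dimensional family $f_t$ through $f$. Add parameters until the variations of $u_1$ at $x$, and of $u_2$ at $\Phi^f(x)$, span all allowed 2-jets.

Let $j_1(t,x)$ be the 1-jet of $u_1^{f_t}$ at $x$, and let $j_2(t,x)$ be the 1-jet of $u_2^{f_t}$ at $\Phi^{f_t}(x)$. Both maps are local submersions. For the contact form $\vartheta=ds-p\cdot dx$, identity (7.2) says that
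$$j_1^*\vartheta=\partial_tu_1\cdot dt=\lambda\,j_2^*\vartheta.$$
If $\alpha$ is the pullback of a contact form by a submersion, then the tangent space to the fiber is
$$\{\xi:\ \alpha(\xi)=0,\ (\iota_\xi d\alpha)\wedge\alpha=0\}.$$
This space is unchanged when $\alpha$ is multiplied by a nonvanishing function. So $j_1$ and $j_2$ have the same local fibers. Hence $j_2=\kappa\circ j_1$ for a local contact map
$$\kappa(x,s,p)=(X,U,P).$$

**Step 3: $X$ and $U$ do not depend on $p$.** Choose coordinates with $\sigma_1^{\rm sym}=I$ at the point considered. For any trace-free symmetric matrix $S$, there is a variation of $u_1$ with zero 1-jet and Hessian $S$ at that point. Along this variation, $j_1$ and $j_2$ are stationary, and so are $\sigma_1$ and $\sigma_2$ at the corresponding points. The matrix
$$D_x\Phi=X_x+X_s\otimes du_1+X_p\nabla^2u_1$$
has variation $X_pS$, and it remains conformal. With $B=(D_x\Phi)^{-1}X_p$, this means
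$$BS+SB^T=m(S)I$$
for a linear function $m$.

Testing on a null vector shows that $m(S)=0$ when $S$ is singular. Since $n\ge3$, singular matrices span the trace-free symmetric matrices, so $m=0$. Thus $(B^T\xi)\cdot S\xi=0$ for all $\xi$ and $S$. For $\xi\ne0$ the vectors $S\xi$ fill $\mathbb R^n$. Hence $X_p=0$. The contact condition gives $U_p=P\cdot X_p=0$.

It follows that, for fixed $x$, both $\Phi^{f_t}(x)$ and $u_2^{f_t}(\Phi^{f_t}(x))$ are constant along any path on which $u_1^{f_t}(x)$ is constant. Let $\Phi_s$ be the diffeomorphism belonging to the constant boundary value $s$. For accessible $(f,x)$ we conclude that
$$\Phi^f(x)=\Phi_{u_1^f(x)}(x),\qquad u_2^f(\Phi^f(x))=u_1^f(x). \tag{7.3}$$

**Step 4: the fluxes.** Let $\tilde J$ be the first term on the right of (1.1). It is defined on $\mathcal R$, since (7.3) gives $D=D_x\Phi^f$ there.

Let $(f,x)$ be accessible, and work near $x$. For $u$ close to $u_1^f$, put $\Psi_u(y)=\Phi_{u(y)}(y)$ and $\tilde u=u\circ\Psi_u^{-1}$. Then
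$$\operatorname{div}\tilde J(\cdot,u,du)=\Psi_u^*\operatorname{div}J_2(\cdot,\tilde u,d\tilde u).$$
By (7.3), the map $u\mapsto\tilde u$ sends $u_1^{f+h}$ to $u_2^{f+h}$ for small $h$.

A variation $v$ of $u$ at $u_1^f$ induces the variation $\tilde v$ given by $\tilde v\circ\Phi^f=(1-d\tilde u\cdot\partial_s\Phi_s)\,v$. Taking $v=v_1^1>0$ and using (7.2) identifies the factor as $\lambda^{-1}$. So the linearization of $\operatorname{div}\tilde J$ at $u_1^f$ is
$$v\mapsto(\Phi^f)^*L_2\tilde v=L_1v.$$
Comparing principal parts shows that $\partial_p(J_1-\tilde J)$ is antisymmetric throughout $\mathcal R$.

A vector field with antisymmetric derivative on a connected open set is affine. Both fluxes vanish at $p=0$. Therefore $J_1-\tilde J=\omega(x,s)p$ on $\mathcal R$, where
$$\omega=\sigma_1-\Phi_s^*\sigma_2$$
is evaluated at the constant solution $s$. This tensor is antisymmetric and smooth up to the boundary. Equality of the linearizations at $s$ gives $\partial_i\omega^{ij}=0$, and (7.1) gives $\omega\nu=0$. ∎

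### Proof of Corollary 2

Fix $(x,s)$, and choose target coordinates in which $\Phi_s$ is the identity. Put $Y=\partial_s\Phi_s(x)$. For small $p$, formula (1.1) reads
$$a_1(x,s,p)\,\gamma_1p=a_2\Big(x,s,\frac p{1+Y\cdot p}\Big)\Big[\gamma_2p-\frac{p\cdot\gamma_2p}{1+Y\cdot p}\,Y\Big]+\omega p.$$
The terms linear in $p$ show that $\omega=0$ and that $\gamma_1,\gamma_2$ are proportional. The full identity then makes $Y$ parallel to $\gamma_1p$ for every small $p\ne0$. Hence $Y=0$.

So $\Phi_s$ is independent of $s$, and (1.1) becomes $a_1\gamma_1=\Phi^*(a_2\gamma_2)$. If $\gamma_1=\gamma_2=\gamma(x)$, then $\Phi$ is conformal. By (F3) it is the identity, and $a_1=a_2$ on $\mathcal R$. ∎
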